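\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{fact}[proposition]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{convention}[proposition]{Convention}
\newtheorem{example}[proposition]{Example}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\Gm}{\mathcal{G}}
\newcommand{\Ev}{\mathcal{E}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\pass}{\mathsf{pass}}
\newcommand{\var}[1]{\mathit{#1}}

\title{From Parity to Weak Alternating Automata\\ with Polynomially Many States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
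\maketitle

\begin{abstract}
We prove that every alternating parity automaton on infinite words, with $n$
states and $k$ priorities, is equivalent to a weak alternating automaton with
$O(n^4k\log n)$ states. The previous bound was quasi-polynomial. The
transitions of the weak automaton may be exponentially long, but they can be
evaluated in polynomial space. It follows that alternating parity automata have
unambiguous B\"uchi equivalents of singly exponential size, and that model
checking Markov chains against them is PSPACE-complete.

Our main tool is a centrepoint theorem for strategies in parity games. It also
shows that a nested fixpoint of depth $k$ over a set of $n$ elements can be
found from $O(n^2\log(nk))$ values of the underlying function. This last result
applies to coalgebra automata of every type.
\end{abstract}

\section{Introduction}

An automaton that classifies infinite objects draws its power from two sources:
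the way in which its runs branch, and the condition by which its infinite runs
are judged. Much of automata theory consists of constructions that simplify one
of the two, together with estimates of the number of states that this costs.

Kupke and Venema~\cite{KuVe} showed that the central constructions of this kind
do not depend on the shape of the input. For coalgebras of any set functor that
preserves weak pullbacks, alternation can be removed at an exponential cost, and
an $\omega$-regular acceptance condition can be replaced by a parity condition.
They also observed that the resulting bounds on the number of states come from
automata on infinite words, or \emph{streams}.

For stream automata the acceptance condition can be simplified much further.
Every alternating parity automaton is equivalent to a \emph{weak} one, in which
priorities never increase along a run. Weak automata, introduced by Muller,
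Saoudi and Schupp~\cite{MSS}, correspond to fixpoint formulas without
alternation between least and greatest fixpoints. The collapse is special to
streams: on trees, weak automata are strictly less expressive~\cite{AN}.

The cost of this collapse has been studied since the work of Kupferman and
Vardi~\cite{KV98,KV01}. Starting from $n$ states and $k$ priorities, they
obtained $n^{O(k)}$ states in general, and $O(n^2)$ states for B\"uchi automata.
After parity games had been solved in quasi-polynomial time~\cite{CJKLS}, Boker
and Lehtinen~\cite{BL} gave a quasi-polynomial translation. Daviaud,
Jurdzi\'nski and Lehtinen~\cite{DJL} improved it to $n^{O(\log n)}$ states, and
to polynomially many if $k=O(\log n)$. Their construction rests on universal
trees, which cannot have polynomial size~\cite{CDFJLP}. The known lower bound for
the translation itself is only $\Omega(n\log n)$, and it was left open whether
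polynomially many states suffice. Our main result is that they do.

\begin{maintheorem}\label{t:main}
Every alternating parity stream automaton $\bbA$ with $n\geq2$ states and $k$
priorities is equivalent to a weak alternating automaton $\bbA^\flat$ with
$O(n^4k\log n)$ states. Given $\bbA$, the transition conditions of $\bbA^\flat$
can be evaluated in polynomial space.
\end{maintheorem}

Since $k\le n$, this is $O(n^5\log n)$ in all cases. As in~\cite{KuVe,DJL}, the
bound counts states. The transitions of $\bbA^\flat$ may be exponentially long,
and the theorem does not solve parity games in polynomial time. We will see that
the question about total length cannot be answered either way without an advance
in complexity theory (Proposition~\ref{p:length}). We will also see that long
transitions do not by themselves explain the theorem, since it fails for Rabin
conditions (Example~\ref{ex:rabin}).

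When a translation is followed by an exponential construction, it is the number
of states that enters the exponent, and long transitions do no harm. This gives
our second result.

\begin{maintheorem}\label{t:prob}
Every alternating parity stream automaton with $n\ge2$ states and $k$ priorities
is equivalent to an unambiguous B\"uchi automaton with $2^{O(n^4k\log n)}$
states. Deciding whether a finite Markov chain satisfies an alternating parity
automaton with at least a given probability is PSPACE-complete.
\end{maintheorem}

Singly exponential disambiguation was known for weak automata~\cite{PW,LSV}, and
the PSPACE bound for alternating B\"uchi automata~\cite{BRV}. For parity automata
these results, combined with~\cite{DJL}, give a quasi-polynomial exponent and
quasi-polynomial space. We know of no better earlier bounds.

The third result concerns a monotone function that is accessible only through
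its values. This is the situation in coalgebraic model checking, where the
functor is a parameter.

\begin{maintheorem}\label{t:query}
Let $A$ be a set with $n\geq1$ elements, let $f:\Pow(A)^k\to\Pow(A)$ be monotone,
and let $\eta_1,\dots,\eta_k\in\{\mu,\nu\}$. The set
$\eta_kX_k\dots\eta_1X_1.\,f(X_1,\dots,X_k)$ can be determined by at most
$\lceil4n^2\ln(3nk)\rceil$ questions of the form `is $a\in f(X_1,\dots,X_k)$?'.
\end{maintheorem}

Parys~\cite{Parys} proved that $\Omega(n^2/\log n)$ evaluations of $f$ are needed
already for one $\mu$ and one $\nu$. So, up to logarithmic factors, further
alternation costs no further questions. Quasi-polynomial upper bounds were given
in~\cite{ANP,HS}. Unlike those algorithms, ours spends exponential time on
choosing its questions.

All three theorems are proved by maintaining a family of candidate strategies and
making tests that each eliminate a fixed fraction of it. This is the principle of
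cutting-plane methods, and of the Aho--Ullman--Yannakakis theorem in
communication complexity~\cite{AUY}. Its closest earlier use is by Chen, Li and
Yannakakis~\cite{CLY}, who approximate the fixpoint of an
$\ell_\infty$-contraction with polynomially many queries; see~\cite{HLSW} for a
formulation by centrepoints. Since parity games reduce to discounted games, some
polynomial bound in Theorem~\ref{t:query} can be expected from their work. We
prove a combinatorial centrepoint theorem directly from history-free determinacy.
The main new step is to carry out the elimination on an infinite stream, inside a
weak automaton that cannot even remember which tests it has made. From the
literature we also take the description of strategies by ordered
trees~\cite{Jur,CFGO}, and B\"uchi's use of Ramsey's theorem~\cite{Buchi}.

The paper is arranged as follows. Section~\ref{s:prel} recalls games and
automata, and Section~\ref{s:centre} contains the centrepoint theorem.
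Theorems~\ref{t:main}, \ref{t:prob} and~\ref{t:query} are proved in
Sections~\ref{s:weak}, \ref{s:unamb} and~\ref{s:query}, respectively.
Section~\ref{s:concl} lists some questions.

\section{Preliminaries}\label{s:prel}

\begin{convention}
Throughout, $C$ is a finite alphabet, and $\gamma=c_0c_1c_2\ldots$ is a stream
over $C$. Natural numbers that index a stream are called \emph{times}. We write
$2=\{0,1\}$, and order $2^V$ pointwise.
\end{convention}

\subsection{Parity games}

A parity game is played by $\exists$ and $\forall$ on a directed graph whose
positions carry \emph{priorities} from a finite set of natural numbers. A player
who cannot move loses. An infinite match is won by $\exists$ iff the greatest
priority seen infinitely often is even. A strategy is \emph{history-free} if it
depends on the current position only.

\begin{fact}[\cite{EJ,Mos}]\label{f:det}
Every position of a parity game is winning for exactly one player. Each player
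has a history-free strategy that wins from all of that player's winning positions.
\end{fact}

We also use the elementary description of reachability games by least fixpoints,
and of safety games by greatest fixpoints.

\subsection{Alternating stream automata}

The following are the chromatic automata of~\cite{KuVe} for the identity functor.

\begin{definition}
An \emph{alternating parity automaton} is a tuple
$\bbA=\langle A,a_I,\Delta,\Omega\rangle$, where $A$ is a finite set of states,
$a_I\in A$, $\Delta:A\times C\to\Pow\Pow A$ and $\Omega:A\to\omega$. It is
\emph{weak} if $\Omega(b)\le\Omega(a)$ whenever $b\in\Phi\in\Delta(a,c)$.

The \emph{acceptance game} on $\gamma$ has basic positions
$(i,a)\in\omega\times A$, of priority $\Omega(a)$. At $(i,a)$, player $\exists$
chooses $\Phi\in\Delta(a,c_i)$, player $\forall$ chooses $b\in\Phi$, and the match
continues at $(i+1,b)$. The automaton \emph{accepts} $\gamma$ if $(0,a_I)$ is
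winning for $\exists$.
\end{definition}

For $X\subseteq A$ we write $X\models\Delta(a,c)$ if $\Phi\subseteq X$ for some
$\Phi\in\Delta(a,c)$, and we call this monotone property of $X$ a
\emph{transition condition}. In algorithmic statements, an automaton is given by
listing its letters, states and priorities, together with a positive Boolean
formula or circuit for each transition condition. Then $\Delta(a,c)$ consists of
the minimal satisfying sets. The \emph{length} of the automaton is the length of
this description.

\subsection{Stratified programs}

It will be convenient to present weak automata as systems of equations.

\begin{definition}
A \emph{program} consists of a finite set $V$ of Boolean variables, a partition of
$V$ into \emph{strata} $V_1,\dots,V_r$, an output variable $x_I$, and an equation
$x=E_x$ for each variable. For $x\in V_s$, the right-hand side $E_x$ is an
arbitrary Boolean function of a letter $c$, of the variables $y\in V_{<s}$, and of
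primed variables $y'$ with $y\in V_{\le s}$. We only require it to be monotone in
the $y'$ with $y\in V_s$.

The \emph{evaluation} of the program on $\gamma$ is a sequence $v_0v_1\ldots$ in
$2^V$. It is defined stratum by stratum as the least solution of the equations,
where at time $i$ we read $c$ as $c_i$, $y$ as $v_i(y)$, and $y'$ as $v_{i+1}(y)$.
The program \emph{accepts} $\gamma$ if $v_0(x_I)=1$.
\end{definition}

Working upwards from the lowest stratum, we can replace every unprimed variable on
a right-hand side by its own right-hand side. This does not change the evaluation,
and it brings the equation for $x\in V_s$ into the form
\begin{equation}\label{eq:nf}
v_i(x)=g_x(c_i,v_{i+1}),
\end{equation}
where $g_x(c,u)$ depends only on $c$ and on the values of $u$ on $V_{\le s}$, and
is monotone in the values on $V_s$.

\begin{proposition}\label{p:prog}
A program with $m$ variables is equivalent to a weak automaton with $2m$ states.
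\end{proposition}

\begin{proof}
The states are the pairs $(x,e)\in V\times2$, and the initial state is $(x_I,1)$.
For $x\in V_s$ put $\Omega(x,e):=2s+e$, and let $\Delta((x,e),c)$ consist of the
sets
\[
\{(y,u(y))\mid y\in V_{<s}\}\cup\{(y,e)\mid y\in V_s,\ u(y)=e\},
\qquad u\in2^V,\ g_x(c,u)=e.
\]
We use only two properties of $\Delta$, the second of which follows from the
monotonicity of $g_x$:
\begin{enumerate}
\item[(a)] the members of $\Delta((x,e),c)$ contain only states of lower strata
and states $(y,e)$ with $y\in V_s$;
\item[(b)] for $u\in2^V$, we have $\{(y,u(y))\mid y\in V\}\models\Delta((x,e),c)$
iff $g_x(c,u)=e$.
\end{enumerate}
By (a) the automaton is weak. We show by induction on $s$ that $\exists$ wins from
$(i,(x,e))$, for $x\in V_s$, iff $v_i(x)=e$.

A match that stays in $V_s\times\{1\}$ is lost by $\exists$. So her winning
positions with such states are those of a reachability game. By (b) and the
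induction hypothesis, they form the least solution of the
equations~\eqref{eq:nf} for $V_s$. A match that stays in $V_s\times\{0\}$ is won by
$\exists$. So her winning positions with such states form the greatest solution of
the dual equations, which is the complement of that least solution.
\end{proof}

\section{Even graphs and their centres}\label{s:centre}

In this section $A$ is a set of $n\ge1$ elements, and $K\subseteq\omega$ is a set
of $k\ge1$ priorities. An \emph{arrow} is a pair $(p,b)\in K\times A$. For a set
$O$ of arrows we put $\overline O:=(K\times A)\setminus O$.

\subsection{Even and odd graphs}

\begin{definition}
A \emph{graph} $G$ consists of a \emph{domain} $U_G\subseteq A$ and a set
$G(a)\subseteq K\times U_G$ for each $a\in U_G$. Any of these sets may be empty,
and we put $G(a):=\varnothing$ for $a\notin U_G$. We read $(p,b)\in G(a)$ as an
edge of priority $p$ from $a$ to $b$.

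The graph is \emph{even} if on every infinite path the greatest priority seen
infinitely often is even. Equivalently, the greatest priority on every cycle is
even. An even graph is \emph{maximal} if no edge can be added within its domain
without destroying this property. \emph{Odd} and maximal odd graphs are defined
likewise. We write $\Ev$ and $\Od$ for the sets of maximal even and maximal odd
graphs.
\end{definition}

\begin{lemma}\label{l:clash}
If $G$ is even, $H$ is odd and $U_G\cap U_H\neq\varnothing$, then
$G(a)\cap H(a)=\varnothing$ for some $a\in U_G\cap U_H$.
\end{lemma}

\begin{proof}
Otherwise $G$ and $H$ have an infinite path in common.
\end{proof}

The next lemma is a form of the known correspondence between maximal even graphs
and ordered trees~\cite{Jur,CFGO}.

\begin{lemma}\label{l:count}
Each of $\Ev$ and $\Od$ has at most $(3nk)^n$ elements.
\end{lemma}

\begin{proof}
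Adding $1$ to all priorities exchanges even and odd, so we only treat $\Ev$. Let
$G\in\Ev$. For $p\in K$ and $a,b\in U_G$, write $a\sim_pb$ if each of $a,b$ can be
reached from the other by a possibly empty path with priorities at most $p$. These
equivalence relations become coarser as $p$ grows. Let $s(a,b)$ be the greatest
$p\in K$ with $a\not\sim_pb$, or $-1$ if there is none.

We order $U_G$ linearly as follows. For the greatest $p\in K$, list the
$\sim_p$-classes so that every edge of priority at most $p$ between distinct
classes leads to an earlier class. Inside each class do the same for the next
smaller priority, and so on. Order the elements of the finest classes arbitrarily.
Every class of every $\sim_p$ is then an interval. Define a graph $\widehat G$ with
domain $U_G$ by
\[
(p,b)\in\widehat G(a)\iff
\big(p\le s(a,b)\text{ and }b<a\big)\text{ or }
\big(p>s(a,b)\text{ and $p$ is even}\big).
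\]

Every edge $(p,b)\in G(a)$ belongs to $\widehat G$. Indeed, if $p\le s(a,b)$, then
$b$ was placed before $a$ when we treated the priority $s(a,b)$. If $p>s(a,b)$,
then $a\sim_pb$, so the edge lies on a cycle of $G$ with greatest priority $p$, and
$p$ is even.

Moreover $\widehat G$ is even. Take a cycle of $\widehat G$ with greatest priority
$p$. Each of its edges stays in a $\sim_p$-class or leads to an earlier one, so the
whole cycle lies in one class. An edge of priority $p$ on it therefore satisfies
the second clause, and $p$ is even.

By maximality $G=\widehat G$. For $a<b$, the number $s(a,b)$ is the maximum of $s$
over the pairs of neighbours from $a$ to $b$. So $G$ is determined by the ordered
list of the elements of $U_G$, each tagged with a value in $K\cup\{-1\}$. There are
at most $(n(k+1)+1)^n\le(3nk)^n$ such lists.
\end{proof}

\subsection{Monotone systems}

\begin{definition}
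A \emph{system} is a family $f=(f_a)_{a\in A}$ of monotone maps
$f_a:\Pow(K\times A)\to2$. In the game $\Gm(f)$, at position $a$ player $\exists$
chooses a set $O$ with $f_a(O)=1$, and $\forall$ chooses $(p,b)\in O$. The priority
$p$ is seen, and the match continues at $b$. We write $W(f)$ for the set of
$a\in A$ that are winning for $\exists$.
\end{definition}

Formally, $(p,b)$ is an intermediate position of priority $p$, and all other
positions have priority $0$.

\begin{lemma}\label{l:split}
For every system $f$ there are $G\in\Ev$ with domain $W(f)$ and $H\in\Od$ with
domain $A\setminus W(f)$ such that
\begin{equation}\label{eq:split}
f_a(G(a))=1\ \text{ for } a\in U_G,\qquad
f_a(\overline{H(a)})=0\ \text{ for } a\in U_H.
\end{equation}
\end{lemma}

\begin{proof}
Consider the variant of $\Gm(f)$ in which $\forall$ moves first: at $a$ he chooses
a set $B$ with $f_a(\overline B)=0$, and $\exists$ chooses an arrow in $B$. Fix
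history-free strategies for this game as in Fact~\ref{f:det}. Let $U_G$ and $U_H$
be the sets of elements of $A$ that are winning in it for $\exists$ and $\forall$,
respectively. For $a\in U_H$, let $H(a)$ be the move of $\forall$ at $a$. For
$a\in U_G$, let $G(a)$ be the set of the replies of $\exists$ to all moves of
$\forall$ at $a$.

The paths of $G$ and $H$ are matches that follow the respective winning strategies.
So $G$ is an even graph and $H$ is an odd graph. The second half
of~\eqref{eq:split} holds by definition. If $f_a(G(a))=0$ for some $a\in U_G$, then
$\overline{G(a)}$ is a move of $\forall$ at $a$, and the reply to it lies both in
$G(a)$ and in $\overline{G(a)}$. So the first half holds as well. By
monotonicity,~\eqref{eq:split} remains true when we extend $G$ and $H$ to maximal
graphs with the same domains.

In $\Gm(f)$, player $\exists$ wins from $U_G$ by always choosing $G(a)$. At
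$a\in U_H$ each of her moves meets $H(a)$, so $\forall$ wins by following edges of
$H$. Hence $U_G=W(f)$.
\end{proof}

\subsection{The centrepoint theorem}

Think of $G(a)$ as the set of outcomes to which a strategy promises to confine the
play from $a$. If the play cannot be confined to a set $O$, then every graph with
$a\in U_G$ and $G(a)\subseteq O$ makes a false promise. The following proposition
provides one even graph whose failure, at any point, discredits many others.

\begin{proposition}\label{p:centre}
Let $G$ be a random even graph, with an arbitrary distribution. There is an even
graph $Z$, called a \emph{centre} of the distribution, such that
\begin{enumerate}
\item[(1)] $\Pr[\,U_G\subseteq U_Z\,]\ge\frac12$;
\item[(2)] $\Pr[\,a\in U_G\text{ and }G(a)\subseteq Z(a)\,]\ge\frac1{2n}$ for every
$a\in U_Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define a system by putting $f_a(O)=1$ iff
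$\Pr[a\in U_G\text{ and }G(a)\subseteq O]\ge\frac1{2n}$. Let $Z$ and $H$ be the even
and the odd graph given by Lemma~\ref{l:split}. Then (2) is the first half
of~\eqref{eq:split}.

If $U_G\not\subseteq U_Z$, then $U_G$ meets $U_H$. By Lemma~\ref{l:clash} there is
then an $a\in U_H$ with $a\in U_G$ and $G(a)\subseteq\overline{H(a)}$. For each
fixed $a\in U_H$ this event has probability less than $\frac1{2n}$, by the second
half of~\eqref{eq:split}. Summing over $a$ gives (1).
\end{proof}

\section{From parity to weak acceptance}\label{s:weak}

Fix an alternating parity automaton $\bbA=\langle A,a_I,\Delta,\Omega\rangle$ with
$n$ states, and a linear order on $A$. Let $K$ be the range of $\Omega$, and let
$k=|K|$. The construction of $\bbA^\flat$ combines four ideas.

\begin{description}
\item[checkpoints:] Given an infinite set of times, we can test whether $\exists$
is able to follow an even graph from one of these times to a later one. This only
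requires solving reachability games.
\item[thinning:] If the test fails at some state at infinitely many checkpoints, we
keep just those checkpoints. The failure then persists under all later thinning.
\item[centres:] By always testing a centre of the graphs that remain, we exhaust
$\Ev$ in $O(n^2\log n)$ tests.
\item[answers as states:] There are exponentially many sequences of answers, so the
automaton cannot store them. But each answer is unaffected by deleting a finite
prefix of the stream. It can therefore be recovered at any time, by states set
aside for that one test.
\end{description}

\subsection{Checkpoints}

Fix a stream $\gamma$, and let $W_i$ be the set of states $a$ such that $\exists$
wins the acceptance game of $\bbA$ from $(i,a)$.

\begin{definition}
The \emph{summary} of a partial match from $(i,a)$ to $(j,b)$, where $i<j$, is the
arrow $(p,b)$ in which $p$ is the greatest priority of the states visited at the
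times $i,\dots,j$.

Let $S\subseteq\omega$ and $O\subseteq K\times A$. We say that $\exists$
\emph{forces $O$ from $(i,a)$ along $S$} if she has a strategy under which every
match from $(i,a)$ either ends with $\forall$ unable to move, or has an initial
part that ends at a time $j\in S$, $j>i$, and has its summary in $O$.
\end{definition}

This property is preserved when $O$ or $S$ is enlarged.

\begin{lemma}\label{l:sound}
Let $Z$ be an even graph, and let $i\in S$. Suppose that $\exists$ forces $Z(a)$
from $(j,a)$ along $S$, for all $a\in U_Z$ and all $j\in S$ with $j\ge i$. Then
$U_Z\subseteq W_i$.
\end{lemma}

\begin{proof}
From $(i,a)$ with $a\in U_Z$, let $\exists$ force $Z(a)$. Unless she wins in
finitely many moves, she arrives at some $(j,b)$ with $j\in S$, $j>i$ and
$b\in U_Z$. There she starts forcing $Z(b)$, and so on. An infinite match is thus
cut into parts whose summaries form a path of $Z$. The match and the path have the
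same greatest priority occurring infinitely often, and this priority is even.
\end{proof}

\begin{lemma}\label{l:ramsey}
For every infinite $S\subseteq\omega$ there are an infinite $S^*\subseteq S$ and a
graph $G\in\Ev$ such that for all $i\in S^*$ we have $W_i=U_G$, and $\exists$ forces
$G(a)$ from $(i,a)$ along $S^*$ for every $a\in U_G$.
\end{lemma}

\begin{proof}
Fix a history-free strategy for $\exists$ that wins from all her winning positions.
For $i<j$ and $a\in W_i$, let $G_{ij}(a)\subseteq K\times W_j$ be the set of
summaries of the partial matches from $(i,a)$ to time $j$ that follow this strategy.
Colour each pair $i<j$ in $S$ by $(W_i,G_{ij})$. By Ramsey's theorem there is an
infinite $S^*\subseteq S$ all of whose pairs have the same colour $(U,G)$.

Then $W_i=U$ for all $i\in S^*$, so $G$ is a graph with domain $U$, and the fixed
strategy forces $G(a)$ as required. Any infinite path of $G$ can be realized, edge
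by edge, between consecutive elements of $S^*$. Since the strategy is history-free,
the resulting match follows it, and is therefore won by $\exists$. So $G$ is even.
Extend it to a maximal even graph with the same domain.
\end{proof}

\subsection{The sequence of tests}

An \emph{answer} is a state $a\in A$ or the symbol $\pass$. For each finite sequence
$h$ of answers we define a family $\Ev_h\subseteq\Ev$ and an even graph $Z_h$. These
do not depend on $\gamma$.

For the empty sequence we take the family $\Ev$. If $\Ev_h$ is empty, let $Z_h$ be
the empty graph. Otherwise let $Z_h$ be the lexicographically first centre of the
uniform distribution on $\Ev_h$. Put
\begin{align*}
\Ev_{h\,\pass}&:=\Ev_h\setminus\{G\mid U_G\subseteq U_{Z_h}\},\\
\Ev_{h\,a}&:=\Ev_h\setminus\{G\mid a\in U_G\text{ and }G(a)\subseteq Z_h(a)\}
&&\text{for }a\in U_{Z_h}.
\end{align*}
Answers $a\notin U_{Z_h}$ will not occur, and for these we put
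$\Ev_{h\,a}:=\varnothing$. By Proposition~\ref{p:centre}, every answer removes at
least a fraction $\frac1{2n}$ of the family. Let
\[
T:=\lceil2n^2\ln(3nk)\rceil.
\]
Then $(3nk)^n(1-\frac1{2n})^T<1$, so by Lemma~\ref{l:count} the family $\Ev_h$ is
empty whenever $h$ has length $T$.

\begin{definition}\label{d:tests}
Given $\gamma$, we define infinite sets $S_0\supseteq S_1\supseteq\dots\supseteq S_T$
and answers $r_0,\dots,r_{T-1}$. Put $S_0:=\omega$. For $t<T$, write $Z_t$ for
$Z_{r_0\dots r_{t-1}}$ and $U_t$ for its domain, and for $a\in A$ put
\[
F_{t,a}:=\{i\in S_t\mid a\in U_t,\text{ and $\exists$ does not force $Z_t(a)$ from
$(i,a)$ along }S_t\}.
\]
If some $F_{t,a}$ is infinite, take the least such $a$, and put $r_t:=a$ and
$S_{t+1}:=F_{t,a}$. Otherwise put $r_t:=\pass$ and $S_{t+1}:=S_t$.

A position $(i,a)$ is \emph{certified} if there is a $t<T$ such that $i\in S_t$,
$a\in U_t$, and none of the sets $F_{t,b}$, $b\in A$, has an element $j\ge i$.
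\end{definition}

\begin{proposition}\label{p:cert}
$\bbA$ accepts $\gamma$ iff $\exists$ has a strategy under which every match from
$(0,a_I)$ visits a certified position or ends with $\forall$ unable to move.
\end{proposition}

\begin{proof}
Certified positions are winning for $\exists$ by Lemma~\ref{l:sound}. This proves
the direction from right to left.

For the converse, apply Lemma~\ref{l:ramsey} to $S_T$, obtaining $S^*$ and
$G\in\Ev$. Since $\Ev_{r_0\dots r_{T-1}}$ is empty, the graph $G$ is removed by some
answer $r_t$.

Suppose that $r_t$ is a state $a$. Then $a\in U_t$, $a\in U_G$ and
$G(a)\subseteq Z_t(a)$. Take any $i\in S^*$. From $(i,a)$, player $\exists$ forces
$G(a)$ along $S^*$, and hence $Z_t(a)$ along $S_t$. This contradicts
$S^*\subseteq S_{t+1}=F_{t,a}$.

So $r_t=\pass$. This means that all the sets $F_{t,b}$ are finite, and that
$U_G\subseteq U_t$. Choose $i\in S^*$ greater than all elements of these sets. Since
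$W_i=U_G$, every position $(i,a)$ with $a\in W_i$ is certified. A winning strategy
from $(0,a_I)$ leads to such a position, unless $\forall$ is unable to move before
time $i$.
\end{proof}

\subsection{The automaton $\bbA^\flat$}

We now express Definition~\ref{d:tests} as a program. For $t=0,\dots,T-1$ in turn it
has five strata, which consist of the following variables, with $a,b\in A$ and
$p\in K$:
\[
\var{mark}_t;\qquad\var{reach}_{t,a,p,b};\qquad\var{fail}_{t,a};\qquad
\var{later}_{t,a};\qquad\var{fin}_{t,a}.
\]
A last stratum consists of variables $\var{win}_a$, and the output variable is
$\var{win}_{a_I}$.

In the equations, $\hat r_t$ stands for the least $a$ such that $\var{fin}_{t,a}$ is
false, or for $\pass$ if there is none. Further, $\hat Z_t$ stands for
$Z_{\hat r_0\dots\hat r_{t-1}}$, and $\hat U_t$ for its domain. Thus $\hat Z_t$ is a
fixed function of the unprimed variables $\var{fin}_{s,a}$ with $s<t$, and it may be
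used in any later stratum. We write $p\sqcup d$ for $\max(p,\Omega(d))$.
\begin{align*}
\var{mark}_t&=\begin{cases}
1&\text{if }t=0,\\
\var{mark}_{t-1}&\text{if $t>0$ and }\hat r_{t-1}=\pass,\\
\var{fail}_{t-1,a}&\text{if $t>0$ and }\hat r_{t-1}=a\in A,
\end{cases}\\
\var{reach}_{t,a,p,b}&=\Big[\big\{d\in A\ \big|\
\var{reach}'_{t,a,p\sqcup d,d}\vee
\big(\var{mark}'_t\wedge(p\sqcup d,d)\in\hat Z_t(a)\big)\big\}
\models\Delta(b,c)\Big],\\
\var{fail}_{t,a}&=\var{mark}_t\wedge(a\in\hat U_t)\wedge
\neg\var{reach}_{t,a,\Omega(a),a},\\
\var{later}_{t,a}&=\var{fail}_{t,a}\vee\var{later}'_{t,a},\\
\var{fin}_{t,a}&=\neg\var{later}_{t,a}\vee\var{fin}'_{t,a},\\
\var{win}_a&=\bigvee_{t<T}\Big(\var{mark}_t\wedge(a\in\hat U_t)\wedge
\bigwedge_{b\in A}\neg\var{later}_{t,b}\Big)\ \vee\
\Big[\{d\in A\mid\var{win}'_d\}\models\Delta(a,c)\Big].
\end{align*}
Each right-hand side mentions variables of its own stratum only in primed form, and
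is monotone in them. So this is a program. Let $\bbA^\flat$ be the weak automaton
that Proposition~\ref{p:prog} associates with it.

\subsection{Proof of the main theorem}

\begin{lemma}\label{l:eval}
In the evaluation on $\gamma$, the following hold for every $t<T$ and at every time
$i$:
\begin{enumerate}
\item[(1)] $\hat Z_t=Z_t$, and $\var{mark}_t$ is true iff $i\in S_t$;
\item[(2)] $\var{fail}_{t,a}$ is true iff $i\in F_{t,a}$;
\item[(3)] $\var{later}_{t,a}$ is true iff $F_{t,a}$ has an element $j\ge i$;
\item[(4)] $\var{fin}_{t,a}$ is true iff $F_{t,a}$ is finite; hence $\hat r_t=r_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $t$. Item (1) is clear for $t=0$, and otherwise follows from the
induction hypothesis.

Given (1), the equations for $\var{reach}_{t,a,p,b}$, with $a$ fixed, describe a
reachability game. It is the acceptance game of $\bbA$, with current state $b$,
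extended by a record $p$ of the greatest priority seen so far. The target is reached
by a move to a time in $S_t$ after which the record and the state form an arrow of
$Z_t(a)$. So in the least solution $\var{reach}_{t,a,\Omega(a),a}$ is true at time
$i$ iff $\exists$ forces $Z_t(a)$ from $(i,a)$ along $S_t$. This gives (2).

If $E$ does not involve $x$, the least solution of $x=E\vee x'$ makes $x$ true at
time $i$ iff $E$ is true at some time $j\ge i$. This gives (3), and then (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:eval}, the first disjunct in the equation for $\var{win}_a$ holds at
time $i$ iff $(i,a)$ is certified. So the last stratum describes the reachability
game of Proposition~\ref{p:cert}, and $\bbA^\flat$ is equivalent to $\bbA$. The
program has
\[
m=T(n^2k+3n+1)+n
\]
variables, and $\bbA^\flat$ has $2m$ states. As $k\le n$, this is $O(n^4k\log n)$.

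It remains to bound the space. A graph can be written with $n+n^2k$ bits. It is even
iff no edge of odd priority $p$ lies on a cycle with priorities at most $p$. So
evenness, and hence membership of $\Ev$, can be checked in polynomial time. To find
$Z_h$ for a sequence $h$ of length less than $T$, we compute and store the graphs
$Z_{h'}$ for the prefixes $h'$ of $h$ in order of length. Given the earlier ones,
membership of $\Ev_{h'}$ is decidable in polynomial time. We then run through all
graphs $Z$, and check the conditions of Proposition~\ref{p:centre} by counting. All
this takes polynomial space. Hence so does the evaluation of the right-hand sides,
of the functions $g_x$, and of the transition conditions of $\bbA^\flat$.
\end{proof}

\subsection{The role of long transitions}

The only part of the program that may be hard to compute is the map $h\mapsto Z_h$.
This places the question about total length between two open problems. The second
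item below is a nonuniform version of the known link with parity games~\cite{BL,DJL}.

\begin{proposition}\label{p:length}
Consider the statement $(*)$: every alternating parity automaton has a weak equivalent
whose length is bounded by a fixed polynomial in its own length.
\begin{enumerate}
\item[(1)] If $\mathrm{NP}\subseteq\mathrm{P/poly}$, then $(*)$ holds.
\item[(2)] If $(*)$ holds, then parity games are decided by circuits of polynomial
size.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Stockmeyer's theorem~\cite{Sto}, the number of inputs accepted by a circuit can
be estimated within a factor $2$ in polynomial time with a $\Sigma^p_2$-oracle. For
nonempty $\Ev_h$, redefine $Z_h$ as the first even graph $Z$ such that, for each answer
in $U_Z\cup\{\pass\}$, the estimated number of graphs removed is at least $\frac1{8n}$
times the estimate of $|\Ev_h|$. Every centre has this property. Conversely, the
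property implies that each answer removes a fraction at least $\frac1{32n}$. So the
construction remains correct if we replace $T$ by $16T$.

Now $h\mapsto Z_h$ is computable in polynomial time with an oracle in the polynomial
hierarchy, so by assumption it has circuits of polynomial size. Each $g_x$ then has a
circuit of polynomial size in which no negation lies between an input from the stratum
of $x$ and the output. In this circuit and in its negation, push all negations to the
inputs, and read the literal `$u(y)=e$' as the state $(y,e)$. This gives transition
conditions with the properties (a) and (b) from the proof of Proposition~\ref{p:prog}.

(2) We may restrict attention to games on $\{1,\dots,N\}$ with priorities at most $N$
and without dead ends or loops. Code such a game by a word $u$ that lists its edges,
sorted by source. The letter for an edge $(x,y)$ records $x$, $y$, the owner and the
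priority $q$ of $x$, and whether this is the last edge out of $x$.

Take an automaton with states $(x,p)$ of priority $p$, starting in $(1,0)$. On a letter
with a source other than $x$, it moves from $(x,p)$ to $(x,0)$. On a letter for $(x,y)$,
the owner of $x$ moves to $(y,q)$ or, unless the edge is the last one, may choose $(x,0)$
instead. This automaton depends only on $N$, has polynomial length, and accepts
$u^\omega$ iff $\exists$ wins the game from vertex $1$. Use its weak equivalent as
advice. Whether a weak automaton accepts $u^\omega$ is decided in polynomial time, by one
fixpoint computation for each priority, with times taken modulo $|u|$.
\end{proof}

Next we check that unrestricted transitions do not make every acceptance condition cheap
to remove.

\begin{example}\label{ex:rabin}
Let the letters be the sets $X\subseteq\{0,1\}^n$, and let the states be the pairs
$(j,e)$ with $j<n$ and $e\in2$. On the letter $X$, player $\exists$ chooses $\alpha\in X$,
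and $\forall$ chooses a state $(j,\alpha_j)$. She wins an infinite match if some $(j,e)$
occurs infinitely often while $(j,1-e)$ does not. This is a Rabin condition with $2n$
pairs.

The stream $(XY)^\omega$ is accepted iff $X\cap Y\ne\varnothing$. If the sets meet, then
$\exists$ always chooses the same $\alpha$. If they are disjoint, $\forall$ keeps a vector
$\beta$. When $\alpha\ne\beta$, he chooses a $j$ with $\alpha_j\ne\beta_j$ and flips
$\beta_j$. Otherwise he repeats his previous $j$ (any $j$ in the first round). The second
case never occurs twice in a row, so every $j$ that he chooses infinitely often occurs
infinitely often with both values.

Consider an equivalent parity automaton with a set $Q$ of $m$ states. Its acceptance game
on $(XY)^\omega$, with times taken modulo $2$, is described by a system on $2\times Q$ in
which $f_{(0,q)}$ depends only on $X$, and $f_{(1,q)}$ only on $Y$. For $Y$ the complement
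$X^c$ of $X$, let $H_X$ be the odd graph given by Lemma~\ref{l:split}. If $H_X=H_{X'}$,
then this graph lets $\forall$ win on both $(X\,X'^c)^\omega$ and $(X'X^c)^\omega$, so
$X=X'$. Lemma~\ref{l:count} now gives $(6m^2)^{2m}\ge2^{2^n}$, so $m$ is exponential in
$n$.
\end{example}

\section{Unambiguous automata and Markov chains}\label{s:unamb}

A nondeterministic B\"uchi automaton, possibly with several initial states, is
\emph{unambiguous} if it has at most one accepting run on each stream. Singly exponential
translations from weak to unambiguous automata are known~\cite{PW,LSV}. We give a
breakpoint construction in the spirit of~\cite{MH,LSV}, because we need to see that it
works in polynomial space when the equations can only be evaluated.

\begin{proposition}\label{p:unamb}
A program with $m$ variables is equivalent to an unambiguous B\"uchi automaton with
$2\cdot8^m$ states. Whether a triple is a transition of this automaton is determined by
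$O(m)$ values of the functions $g_x$.
\end{proposition}

\begin{proof}
For $u,w\in2^V$ define $g(c,u,w)\in2^V$ as follows. Its value at $x\in V_s$ is the value of
$g_x$ on the letter $c$, with $V_{<s}$ read in $u$ and $V_s$ read in $w$. This map is
monotone in $w$. Call a sequence $v_0v_1\ldots$ \emph{consistent} if
$v_i=g(c_i,v_{i+1},v_{i+1})$ for all $i$. For such a sequence define approximations
\[
v^j_j:=0,\qquad v^j_i:=g(c_i,v_{i+1},v^j_{i+1})\quad(i<j).
\]
By monotonicity, $v^j_i\le v^{j+1}_i\le v_i$. Each equation involves finitely many values,
so on $V_s$ the suprema $\sup_jv^j_i$ form the least solution of the equations for $V_s$,
with the lower strata read in $v$. By induction on the strata, $v$ is the evaluation iff
for every $i$ there is a $j>i$ with $v^j_i=v_i$.

Define \emph{breakpoints} by putting $i_0:=0$, and letting $i_{\ell+1}$ be the least
$j>i_\ell$ with $v^j_{i_\ell}=v_{i_\ell}$, if there is one. An equality $v^j_i=v_i$
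propagates from $i$ to all earlier times. So a consistent sequence is the evaluation iff
it has infinitely many breakpoints.

The automaton guesses $v$ and its breakpoints. Its states are the tuples
$(u,w,z,e)\in(2^V)^3\times2$. A state is accepting if $e=1$, and initial if in addition
$u(x_I)=1$. There is a transition on $c$ from $(u,w,z,e)$ to
$(\tilde u,\tilde w,\tilde z,\tilde e)$ iff the following hold:
\begin{enumerate}
\item[(i)] $u=g(c,\tilde u,\tilde u)$;
\item[(ii)] if $\tilde e=0$, then $w=g(c,\tilde u,\tilde w)$ and $z=g(c,\tilde u,\tilde z)$;
\item[(iii)] if $\tilde e=1$, then $w=g(c,\tilde u,0)$ and $z=0$;
\item[(iv)] if $e=1$, then $w=u$; if moreover $\tilde e=0$, then $z\ne u$.
\end{enumerate}
In an accepting run the first components form a consistent sequence $v$, by (i). Let $j$ be
the first time after $i$ at which $e=1$. By (ii) and (iii), the second and third components
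at time $i$ are $v^j_i$ and $v^{j-1}_i$. By (iv), the times with $e=1$ are then exactly the
breakpoints of $v$. So $v$ is the evaluation, the program accepts, and the run is uniquely
determined. Conversely, if the program accepts, then its evaluation, approximations and
breakpoints form an accepting run.
\end{proof}

By a \emph{Markov chain} we mean a finite one, with rational probabilities, an initial
state, and states labelled by letters. In the notation of~\cite{KuVe} it is a pointed
coalgebra for the functor $C\times\mathsf D_\omega$. It generates a random stream.

\begin{fact}[\cite{BKKMW}]\label{f:nc}
Given a Markov chain and an unambiguous B\"uchi automaton, the probability that the automaton
accepts the generated stream is computable in NC, and hence in polylogarithmic space.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{t:prob}]
Apply Proposition~\ref{p:unamb} to the program of Section~\ref{s:weak}. This gives an
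unambiguous automaton with the stated number of states. Since the functions $g_x$ can be
evaluated in polynomial space, a transducer with polynomial work space can write this
automaton out. Run the algorithm of Fact~\ref{f:nc} on its output, recomputing each bit when
it is needed. The output has exponential length, so the combined procedure, including the
comparison with the threshold, uses polynomial space. Hardness for PSPACE holds already for
nondeterministic B\"uchi automata~\cite{CY}.
\end{proof}

\section{Evaluation of nested fixpoints}\label{s:query}

We return to the setting of Section~\ref{s:centre}. For a single system, as opposed to a
stream, both outcomes of one question can be made informative.

\begin{proposition}\label{p:query}
For every system $f$, the set $W(f)$ can be determined from at most
$\lceil4n^2\ln(3nk)\rceil$ adaptively chosen values $f_a(O)$.
\end{proposition}

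\begin{proof}
Say that the answer $f_a(O)=0$ \emph{refutes} $G\in\Ev$ if $a\in U_G$ and $G(a)\subseteq O$,
and that the answer $f_a(O)=1$ \emph{refutes} $H\in\Od$ if $a\in U_H$ and
$H(a)\cap O=\varnothing$. A pair $(G,H)\in\Ev\times\Od$ is \emph{open} if
$U_G\cap U_H\ne\varnothing$ and neither graph has been refuted so far.

As long as there are open pairs, let $(G,H)$ be uniformly distributed over them, and let $Z$
be a centre of the distribution of $G$. With probability at least $\frac12$ we have
$U_G\subseteq U_Z$, so that $U_Z$ meets $U_H$. By Lemma~\ref{l:clash} and averaging, there is
an $a\in U_Z$ such that
\[
\Pr[\,a\in U_H\text{ and }H(a)\cap Z(a)=\varnothing\,]\ge\tfrac1{2n}.
\]
We ask for $f_a(Z(a))$. If the answer is $1$, it closes at least a fraction $\frac1{2n}$ of
the open pairs, by the choice of $a$. If it is $0$, the same holds by
Proposition~\ref{p:centre}(2). Initially there are at most $(3nk)^{2n}$ open pairs, so none is
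left after the stated number of questions.

The two graphs of Lemma~\ref{l:split}, with domains $W(f)$ and $A\setminus W(f)$, are never
refuted, by~\eqref{eq:split} and monotonicity. Since no pair is open, the domain of every
unrefuted $G\in\Ev$ is disjoint from $A\setminus W(f)$. So $W(f)$ is the union of the domains
of the unrefuted members of $\Ev$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:query}]
Choose priorities $p_1<\dots<p_k$ such that $p_j$ is even iff $\eta_j=\nu$. For a set $O$ of
arrows let $O_j:=\{b\mid(p_j,b)\in O\}$, and put $f_a(O)=1$ iff $a\in f(O_1,\dots,O_k)$. The
standard game characterization of nested fixpoints (see~\cite{BKMP,HS}) states that
$\eta_kX_k\dots\eta_1X_1.\,f(X_1,\dots,X_k)$ is the set of winning positions of $\exists$ in
the game of this system. Now apply Proposition~\ref{p:query}.
\end{proof}

For the last statement we use the notions of~\cite{KuVe}. An alternating parity
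$\F$-automaton has a transition map $\Delta:A\to\Pow\Pow\F A$. In its acceptance game on a
coalgebra $\langle S,\sigma\rangle$, a round from $(s,a)$ has four moves: $\exists$ chooses
$\Phi\in\Delta(a)$, $\forall$ chooses $\varphi\in\Phi$, $\exists$ chooses $Y\subseteq S\times A$
with $(\sigma(s),\varphi)\in\overline\F Y$, and $\forall$ chooses the next position in $Y$. Here
$\overline\F$ is relation lifting, which is monotone.

\begin{corollary}
Let $\F$ be any set functor. Consider an alternating parity $\F$-automaton and a finite
$\F$-coalgebra, with $N=|S\times A|\ge2$. The winner at every position $(s,a)$ can be determined
by $O(N^2\log N)$ questions of the form
\begin{equation}\label{eq:onestep}
\text{is there a $\Phi\in\Delta(a)$ with $(\sigma(s),\varphi)\in\overline\F Y$ for all
$\varphi\in\Phi$?}
\end{equation}
\end{corollary}

\begin{proof}
Define a system on $S\times A$ by letting $f_{(s,a)}(O)$ be the answer to~\eqref{eq:onestep} for
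$Y=Y_O:=\{(t,b)\mid(\Omega(b),(t,b))\in O\}$. Take $G$ and $H$ as in Lemma~\ref{l:split}.

From $(s,a)\in U_G$, player $\exists$ wins the acceptance game by choosing a witness $\Phi$ for
the relation $Y_{G(s,a)}$, and then this relation. At $(s,a)\in U_H$, put
$Y^*:=Y_{\overline{H(s,a)}}$. Whatever $\Phi$ she chooses, $\forall$ has a $\varphi\in\Phi$ with
$(\sigma(s),\varphi)\notin\overline\F Y^*$. By monotonicity, the relation that she chooses next is
not contained in $Y^*$, so he can follow an edge of $H$. Hence the winning positions of $\exists$
are those in $W(f)$, and Proposition~\ref{p:query} applies, with $k\le N$.
\end{proof}

\section{Conclusions \& Questions}\label{s:concl}

Measured in states, the parity condition is only polynomially more succinct than the weak
condition for alternating stream automata. In particular, the quasi-polynomial lower bound for
universal trees~\cite{CDFJLP} limits one method of translation, and not the translation problem
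itself.

We have not tried to optimize the exponent. The true cost lies between $\Omega(n\log n)$ and
$O(n^5\log n)$. Our construction tests all states of a centre at once, whereas
Section~\ref{s:query} tests one state at a time. If the latter could be done on streams, it would
save a factor $n$.

The main question that remains concerns time. We do not know whether a polynomial-time algorithm
for parity games would by itself give a polynomial-time translation. By
Section~\ref{s:weak}, it would suffice to have an efficient rule for choosing the graphs $Z_h$
that exhausts $\Ev$ after polynomially many answers. These graphs need not be centres of a uniform
distribution.

Finally, thinning relies on the fact that every infinite match moves arbitrarily far along the
stream. It gives no control over matches that stay within a finite part of the input, and we leave
open whether Theorem~\ref{t:main} holds for two-way alternating automata.

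\end{document}
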